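\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{dff}{Definition}
\newtheorem{paragr}[thm]{}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\Ad}{\mathbf A}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\unit}{\mathbf 1}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\Chow}{\mathit{Chow}}
\newcommand{\DM}{\mathit{DM}_{\mathit{gm}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}

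\title{Weil cohomology with algebraic integer coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Weil cohomology for smooth projective varieties over
$\overline{\FF}_p$ whose values are free modules of finite rank over the ring
of algebraic integers. The integers which can be expressed by radicals are
enough. No prime is inverted and no conjecture on algebraic cycles is assumed.
Over an arbitrary field of characteristic $p$ the same holds after inverting
$p$, and over a perfect field this theory extends to mixed motives. These
results follow from a local-global principle for tensor categories with values
in lattices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

The cohomology that Weil's conjectures called for was modelled on singular
cohomology, which has integer coefficients. Serre observed that the model
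cannot be followed literally. The endomorphisms of a supersingular elliptic
curve over $\overline{\FF}_p$ form an order in a definite quaternion algebra,
and such an order does not act on $\ZZ^2$. The theories found afterwards are
integral at one prime each: \'etale cohomology at a prime $\ell\neq p$, and
crystalline cohomology at $p$.

Serre's objection disappears over the ring $\overline{\ZZ}$ of all algebraic
integers, so one may ask whether a single theory exists over that ring. The
obvious attempt is to glue the classical theories. But if they were the
completions of one theory over $\overline{\ZZ}$, then homological equivalence
would be independent of $\ell$, and this is an open problem \cite{vDdB}. To our
knowledge, no Weil cohomology in characteristic $p$ was known with coefficients
in any domain in which two different primes are non-invertible. The aim of this
paper is to show that the question has a positive answer all the same.

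Let $k$ be a field of characteristic $p>0$, and let $\Chow(k)$ be the category
of Chow motives over $k$ with \emph{integer} coefficients. For a commutative
ring $A$, let $\Gr(A)$ be the category of finitely generated projective graded
$A$-modules, with the Koszul sign rule.

\begin{dff}
A \emph{Weil cohomology with coefficients in $A$} is an additive symmetric
monoidal functor $H:\Chow(k)\to\Gr(A)$ such that the Lefschetz motive is sent to
a module concentrated in degree $2$, and such that, for $X$ smooth and
projective, $H^i(X)=0$ unless $0\leq i\leq 2\dim X$.
\end{dff}

Such a functor provides cup products, a K\"unneth isomorphism, a Poincar\'e
pairing which is perfect over $A$, and classes for all cycles with integer
coefficients. When $A$ is a field of characteristic zero this is the usual
notion \cite[4.2.5.1]{And}. We write $H_\ell$ for $\ell$-adic cohomology modulo
torsion and, when $k=\FF_p$, we write $H_p$ for crystalline cohomology modulo
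torsion. Let $\QQ^{\sol}$ be the maximal solvable extension of $\QQ$, and
$\ZZ^{\sol}\subset\overline{\ZZ}$ its ring of integers.

\begin{thmm}[Existence]\label{thm1}
Put $R=\ZZ^{\sol}$ if $k$ is algebraic over $\FF_p$, and $R=\ZZ^{\sol}[1/p]$
otherwise. There is a Weil cohomology $H$ over $k$ with coefficients in $R$
which has the following properties.
\begin{itemize}
\item[1.] \emph{Betti numbers}.--- The $R$-module $H^i(X)$ is free, and its rank
is the $i$-th $\ell$-adic Betti number of $X$.
\item[2.] \emph{Characteristic polynomials}.--- A self-correspondence of $X$ of
degree $0$ has the same characteristic polynomial on $H^i(X)$ as on
$H^i_\ell(X)$, for any $\ell\neq p$.
\item[3.] \emph{Cycles}.--- The class of a cycle vanishes in $H$ as soon as it
vanishes in $H_\ell$ for one $\ell\neq p$. If $k$ is algebraic over $\FF_p$, it
vanishes if and only if the cycle is numerically trivial.
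\end{itemize}
\end{thmm}

In particular, the zeta function of a smooth projective variety over $\FF_q$ is
an alternating product of characteristic polynomials of matrices of algebraic
integers, and these matrices depend functorially on the variety.

\begin{thmm}[Comparison]\label{thm2}
Assume either that $k=\FF_p$ and $R=\ZZ^{\sol}$, or that $k$ is arbitrary and
$R=\ZZ^{\sol}[1/p]$. The theory $H$ can be chosen so that, for each prime $\ell$
which is not invertible in $R$, there is an isomorphism of Weil cohomologies
$$H\otimes_\ZZ\ZZ_\ell\simeq H'_\ell\otimes_\ZZ R\, ,$$
where $H'_\ell$ is a Weil cohomology with coefficients in $\ZZ_\ell$, obtained
from $H_\ell$ by the semisimplification of Proposition \ref{degeneration}. One
can take $H'_\ell=H_\ell$ for all those $\ell$ for which the K\"unneth
projectors are algebraic and homological equivalence is numerical equivalence.
\end{thmm}

\begin{thmm}[Mixed motives]\label{thm3}
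Let $k$ be perfect and $R=\ZZ^{\sol}[1/p]$. There is a symmetric monoidal
triangulated functor
$$\rho:\DM(k,\ZZ[1/p])\longrightarrow D^{\mathit{perf}}(R)$$
from Voevodsky's geometric motives to perfect complexes, such that
$\rho(M(X))^\vee\simeq\bigoplus_iH^i(X)[-i]$ for $X$ smooth and projective.
\end{thmm}

These theorems come from a statement which does not mention varieties. A
\emph{realization} of a tensor category over a ring $A$ is a tensor functor to
finitely generated projective $A$-modules (see \ref{deftensor}).

\begin{thmm}[Local-global principle]\label{thm4}
Let $\C$ be a tensor category with $\End(\unit)=\ZZ$. If $\C$ has a realization
over $\ZZ_\ell$ for every prime $\ell$, then it has a realization over
$\ZZ^{\sol}$.
\end{thmm}

The local realizations are not assumed to be related to each other. They may
even have different kernels. The point of the proof is that each can be
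degenerated, \emph{without losing its lattice}, to a realization which kills all
numerically trivial morphisms. The degenerate realizations are fibre functors of
one Tannakian category, so they can be compared with a global fibre functor, and
the comparison can be made at all primes at once.

With field coefficients, a good deal was known. The theorems of Katz and Messing
\cite{KM} and of Jannsen \cite{Jan} make numerical motives over a finite field
into a Tannakian category, and a fibre functor of this category gives a Weil
cohomology with coefficients in $\overline{\QQ}$. Andr\'e and Kahn \cite{AK1,AK2}
showed how to modify a classical Weil cohomology into a numerical one over the
same field of coefficients, by means of a monoidal Wedderburn splitting. These
constructions do not keep track of lattices. Integral constructions were
available for special varieties. Deligne \cite{DelOrd} attached lattices to
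ordinary abelian varieties, and Centeleghe and Stix \cite{CS} to most abelian
varieties over $\FF_p$. Milne and Ramachandran \cite{MR} defined integral motives
by combining a rational motive with adelic lattices, their main results being
conditional on the Tate conjecture; our last step is of the same kind. Whether a
number field can serve as field of coefficients is a question of Kontsevich, for
which Milne \cite{Mil} gives evidence of a negative answer. We do not address it.
Theorem \ref{thm4} is similar in spirit to Rumely's local-global principle
\cite{Rum}, which concerns schemes of finite type and is not used here.

Three limits of our results should be stated. We have to invert $p$ when $k$ is
not algebraic over $\FF_p$. We do not prove the weak or the hard Lefschetz
theorem for $H$. And nothing here shows that homological equivalence is
independent of $\ell$, since $H$ is compared with $H'_\ell$ and not with
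$H_\ell$.

\bigskip

The paper has three parts. The first is local. It constructs the numerical
degeneration of a realization over $\ZZ_\ell$, using the Hilbert--Mumford
criterion and the compactness of $\ZZ_\ell$, and then produces a numerical
realization over a field of dimension at most one. The second part introduces a
ring of ad\`eles over which all fibre functors become isomorphic, and deduces a
precise form of Theorem \ref{thm4}. The third part applies this to Chow motives.

\section{Numerical realizations}

\subsection{Tensor categories}

\begin{paragr}\label{deftensor}
A \emph{tensor category} is a small additive symmetric monoidal category in
which the tensor product is biadditive and every object has a dual. A
\emph{tensor functor} is an additive strong symmetric monoidal functor. A
\emph{realization} of a tensor category over a commutative ring $A$ is a tensor
functor to the category of finitely generated projective $A$-modules.

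In the first two parts, $\C$ denotes a tensor category such that
\emph{$\End(\unit)$ is a subring of $\QQ$}. Thus every endomorphism $f$ has a
trace $\tr(f)\in\QQ$, and every object has a dimension $d(M)=\tr(1_M)$. A
realization $H$ preserves traces. In particular, over a domain of characteristic
zero, $H(M)$ has rank $d(M)$.
\end{paragr}

\begin{paragr}
A morphism $f:M\to N$ is \emph{numerically trivial} if $\tr(gf)=0$ for all
$g:N\to M$. These morphisms form a two-sided ideal $\N$ which is stable under
tensor product with arbitrary morphisms \cite[7.1.1]{AK1}. We say that a
realization is \emph{numerical} if it sends $\N$ to zero.
\end{paragr}

\subsection{Degeneration of lattices}

\begin{paragr}\label{invariants}
We shall use three classical facts on a product $\Gamma=\prod_j\GL(V_j)$ of
finitely many general linear groups over a field $K$ of characteristic zero, and
a finite dimensional representation $W$ of $\Gamma$.
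\begin{itemize}
\item[(a)] Two disjoint closed $\Gamma$-stable subschemes of $W$ are separated
by an invariant polynomial which is $0$ on the first and $1$ on the second.
\item[(b)] If $W$ is a direct sum of spaces of linear maps between tensor
products of the $V_j$, the invariant polynomials are spanned by the
\emph{complete contractions}. These are obtained by tensoring some components of
a point of $W$, with repetitions allowed, composing with a permutation of the
factors which makes the result an endomorphism, and taking the trace. This is
the first fundamental theorem of invariant theory \cite{Weyl}.
\item[(c)] Let $x\in W(K)$, and let $Z\subset W$ be a closed $\Gamma$-stable
subscheme which meets the closure of the orbit of $x$. Then there is a
cocharacter $\lambda$ of $\Gamma$, defined over $K$, such that
$\lim_{t\to0}\lambda(t)x$ exists and lies in $Z$ \cite[Corollary 4.3]{Kem}.
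\end{itemize}
The use of closed orbits to semisimplify is standard for representations of
algebras. The next proposition adapts it to tensor functors over $\ZZ_\ell$.
\end{paragr}

\begin{prop}\label{degeneration}
If $\C$ has a realization $H$ over $\ZZ_\ell$, then it has a numerical
realization $H'$ over $\ZZ_\ell$.
\end{prop}

\begin{proof}
Put $V_M=\ZZ_\ell^{d(M)}$. A realization with $M\mapsto V_M$ is given by the
following linear maps, which we call its \emph{blocks}:
$$x_f:V_M\to V_N\quad(f:M\to N),\qquad
V_M\otimes V_N\rightleftarrows V_{M\otimes N},\qquad
\ZZ_\ell\rightleftarrows V_\unit\, .$$
They are subject to equations which say that $f\mapsto x_f$ is an additive
functor, that opposite arrows are inverse to each other, and that these arrows
are natural and compatible with the associativity, unit and symmetry
constraints. Each equation involves finitely many blocks and is preserved by
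changes of basis in the spaces $V_M\otimes\QQ_\ell$.

The set of all families of blocks is a product of free $\ZZ_\ell$-modules of
finite rank, so it is compact. Each equation defines a closed subset, and so
does each condition $x_f=0$. It is therefore enough to satisfy a finite set $E$
of equations together with the conditions $x_{f_1}=\dots=x_{f_r}=0$, for given
$f_1,\dots,f_r$ in $\N$.

Consider the finitely many blocks which occur in these conditions. Let $W$ be
the $\QQ_\ell$-vector space of their possible values over $\QQ_\ell$, and let
$\Gamma$ be the product of the groups $\GL(V_M\otimes\QQ_\ell)$ over the finitely
many objects involved. After a choice of bases, $H$ gives a point $x\in W$ with
coordinates in $\ZZ_\ell$ which satisfies $E$. Let $Z\subset W$ be the
subrepresentation defined by $x_{f_1}=\dots=x_{f_r}=0$.

We claim that $Z$ meets the closure of $\Gamma x$. Otherwise there is an
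invariant polynomial $P$ with $P|_Z=0$ and $P(x)=1$. Write $P$ as a linear
combination of complete contractions. The contractions which involve none of the
$x_{f_i}$ contribute the composite of $P$ with the projection of $W$ onto $Z$,
which is zero. So we may assume that every contraction involves some $x_{f_i}$.
Use the monoidal structure of $H$ to identify
$V_{M_1}\otimes\dots\otimes V_{M_a}$ with $H(M_1\otimes\dots\otimes M_a)$. Then
every block of $x$, and every permutation of factors, is the image under $H$ of
a morphism of $\C$. The value at $x$ of one of our contractions is thus
$\tr(g)$, where $g$ is obtained by composing a tensor product of morphisms, one
of which is some $f_i$, with constraints of $\C$. As $g$ belongs to $\N$, this
value is zero. Hence $P(x)=0$, a contradiction.

By \ref{invariants}(c), there is a cocharacter $\lambda$ over $\QQ_\ell$ such
that $x_0=\lim_{t\to0}\lambda(t)x$ exists and lies in $Z$. It defines a
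decreasing filtration of each $V_M\otimes\QQ_\ell$, whose $j$-th step is the sum
of the weight spaces of weight at least $j$. The induced filtration of $V_M$
consists of direct summands, so it can be split over $\ZZ_\ell$. These
splittings define a cocharacter $\lambda'$ over $\ZZ_\ell$ with the same
filtrations as $\lambda$. Thus $\lambda'=u\lambda u^{-1}$ for an element
$u\in\Gamma(\QQ_\ell)$ which preserves the filtrations and is the identity on
the graded pieces. We have $\lambda(t)u^{-1}\lambda(t)^{-1}\to1$ as $t\to0$, so
that
$$x'=\lim_{t\to0}\lambda'(t)x
=u\lim_{t\to0}\big(\lambda(t)u^{-1}\lambda(t)^{-1}\big)\lambda(t)x=ux_0$$
exists and lies in $Z$. The point $x'$ is the component of weight zero of $x$
for a grading defined over $\ZZ_\ell$, so its coordinates are in $\ZZ_\ell$. It
lies in the closure of $\Gamma x$, so it satisfies $E$. Giving arbitrary values
to the remaining blocks, we get the required family.
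\end{proof}

\begin{rem}
The proof exhibits $H'$ as an $\ell$-adic limit of associated graded objects of
$H$, taken over larger and larger finite parts of $\C$. We do not claim that
$H'$ is unique. If $H$ is already numerical, we take $H'=H$.
\end{rem}

\subsection{Realizations over a field}

\begin{paragr}
Let $F$ be a field of characteristic zero. We denote by $\T_F$ the idempotent
completion of the category which has the objects of $\C$ and the morphism spaces
$\big(\Hom(M,N)/\N(M,N)\big)\otimes_\ZZ F$. It is an $F$-linear tensor category
with $\End(\unit)=F$. A numerical realization of $\C$ over an $F$-algebra is the
same thing as an $F$-linear realization of $\T_F$ over that algebra.

The next lemma is Jannsen's argument \cite{Jan}.
\end{paragr}

\begin{lm}\label{tannakian}
If $\C$ has a realization over some $\ZZ_\ell$, then $\T_F$ is a semisimple
Tannakian category over $F$.
\end{lm}

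\begin{proof}
The pairing $(f,g)\mapsto\tr(gf)$ is non-degenerate on $\C/\N$ and has rational
values. It remains non-degenerate after extension of scalars to any field of
characteristic zero, as one sees by choosing a basis of that field over $\QQ$.
Let $K$ be a field containing $F$ and $\QQ_\ell$. Proposition \ref{degeneration}
gives a $K$-linear realization of $\T_K$ over $K$. It preserves traces, so it is
faithful. Hence the morphism spaces of $\T_K$, and therefore those of $\T_F$,
have finite dimension, and nilpotent endomorphisms have trace zero. If $f$ lies
in the radical of an endomorphism algebra of $\T_F$, then all the $gf$ are
nilpotent, so $f=0$. These algebras are thus semisimple, and $\T_F$ is a
semisimple abelian category by \cite[Lemma 2]{Jan}. Its realization over $K$ is
then exact, so it is a fibre functor.
\end{proof}

\begin{paragr}\label{recalltannaka}
By a \emph{Tannakian subcategory} of a Tannakian category $\T$ we mean a
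strictly full subcategory containing $\unit$ and stable under sums, tensor
products, duals and subquotients. The fibre functors of $\T$ form an affine
gerbe \cite[1.12]{DelTan}, and restriction to a Tannakian subcategory induces
faithfully flat morphisms on their automorphism groups \cite[2.21]{DM}. Suppose
that $\T''$ is generated by a Tannakian subcategory $\T'$ and one object $M$. For
a fibre functor $\omega$ of $\T''$, the kernel of
$\mathrm{Aut}^\otimes(\omega)\to\mathrm{Aut}^\otimes(\omega|_{\T'})$ is then a
closed subgroup of $\GL(\omega(M))$.

We also use Grothendieck's theorem that, over a perfect field of cohomological
dimension at most $1$, an affine gerbe whose automorphism groups are smooth and
of finite type has an object. Such a gerbe has an object over a finite extension
\cite[6.20]{DelTan}, so this is \cite[Theorem 3.5]{Spr}. The following way of
removing the finiteness condition is due to Deligne, in the case of an
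algebraically closed field; see \cite{Cou}.
\end{paragr}

\begin{prop}\label{neutral}
Let $F$ be a field of characteristic zero and of cohomological dimension at most
$1$. Every Tannakian category $\T$ over $F$ has a fibre functor over $F$.
\end{prop}

\begin{proof}
Consider the pairs $(\T',\omega')$ made of a Tannakian subcategory and a fibre
functor of it over $F$, ordered by extension. By Zorn's lemma there is a maximal
pair. Let $M$ be an object of $\T$, and let $\T''$ be generated by $\T'$ and $M$.
By \ref{recalltannaka}, the fibre functors of $\T''$ endowed with an isomorphism
between their restriction to $\T'$ and $\omega'$ form an affine gerbe over $F$
whose automorphism groups are of finite type. These groups are smooth because
$F$ has characteristic zero. So the gerbe has an object over $F$. By transport
of structure, $\omega'$ extends to $\T''$. Maximality gives $M\in\T'$.
\end{proof}

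\section{Gluing}

\subsection{Locally closed fields}

\begin{df}
An algebraic extension $F$ of $\QQ$ is \emph{locally closed} if it has no real
embedding and if, for every prime $\ell$ and every embedding
$\iota:F\to\overline{\QQ}_\ell$, the compositum $\iota(F)\QQ_\ell$ is equal to
$\overline{\QQ}_\ell$.
\end{df}

\begin{ex}\label{solvable}
The field $F=\QQ^{\sol}$ is locally closed. Indeed, suppose that
$E=\iota(F)\QQ_\ell$ is not algebraically closed. Local Galois groups are
solvable and $E$ contains all roots of unity, so some $a\in E^\times$ is not an
$r$-th power, for some prime $r$. The element $a$ lies in $\iota(L)\QQ_\ell$ for
a number field $L\subset F$. If $b\in\iota(L)$ is close enough to $a$, then $a/b$
is an $r$-th power. But $b$ is an $r$-th power in $\iota(F)$, which is a
contradiction.

Moreover, $\QQ^{\sol}$ contains the Hilbert class field of each of its number
fields. By the principal ideal theorem, finitely generated projective modules
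over $\ZZ^{\sol}$, or over $\ZZ^{\sol}[1/p]$, are therefore free.
\end{ex}

\begin{paragr}\label{uniform}
Let $F$ be locally closed. It has cohomological dimension at most $1$ by
\cite[II.3.3, Proposition 9]{Ser}.

Let $L\subset F$ be a number field, $w$ a finite place of $L$, and $E$ a finite
Galois extension of $L_w$. Then \emph{there is a number field $L'$, with
$L\subset L'\subset F$, all of whose completions above $w$ contain $E$.} To see
this, attach to each $L'$ the finite set of its places above $w$ at which the
completion does not contain $E$. These sets form an inverse system. Its limit is
empty because $F$ is locally closed, so one of the sets is empty.
\end{paragr}

\subsection{The adelic comparison isomorphism}

\begin{paragr}\label{adeles}
We fix a locally closed field $F$ and a non-empty set $\Sigma$ of primes. Let
$R$ be the ring of elements of $F$ which are integral at all places above
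$\Sigma$. For $\ell\in\Sigma$, put $R_\ell=R\otimes_\ZZ\ZZ_\ell$ and
$F_\ell=F\otimes_\QQ\QQ_\ell$. These rings are the unions, over the number fields
$L\subset F$, of the rings $\prod_{w|\ell}\mathcal O_{L_w}$ and
$\prod_{w|\ell}L_w$. We define
$$\widehat R=\prod_{\ell\in\Sigma}R_\ell
\qquad\text{and}\qquad \Ad=\widehat R\otimes_\ZZ\QQ\, .$$
The ring $\Ad$ is an $F$-algebra containing $\widehat R$, and
$F\cap\widehat R=R$. It is the union of the subrings
$$\widehat R[1/n]=\prod_{\ell\in\Sigma,\ \ell|n}F_\ell\ \times
\prod_{\ell\in\Sigma,\ \ell\nmid n}R_\ell\, .$$
The components of an element of $\Ad$ need not be defined over a common number
field. This freedom is needed in the next lemma.

We say that a ring $A$ \emph{has sections} if every smooth surjective morphism
from an affine scheme to $\Spec A$ has a section.
\end{paragr}

\begin{lm}\label{sections}
The rings $R_\ell$, $F_\ell$ and $\Ad$ have sections.
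\end{lm}

\begin{proof}
A smooth surjective affine scheme over a filtered union of rings comes from a
smooth surjective affine scheme over one of them
\cite[8.8.2, 8.10.5, 17.7.8]{EGA}. So, in the case of $R_\ell$, we may start with
such a scheme $X$ over $\prod_{w|\ell}\mathcal O_{L_w}$. By Hensel's lemma, the
part of $X$ above $\mathcal O_{L_w}$ has a point in the integers of a finite
unramified extension of $L_w$. By \ref{uniform}, $X$ then has a point in
$\prod_{w'|\ell}\mathcal O_{L'_{w'}}$ for some number field $L'\subset F$. The
case of $F_\ell$ is the same, because a non-empty variety over $L_w$ has a point
in a finite Galois extension.

A point of an affine scheme with values in a product of rings is a family of
points with values in the factors. Hence any product of rings which have
sections has sections. This applies to $\widehat R[1/n]$, and the first sentence
of the proof gives the result for $\Ad$.
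\end{proof}

\begin{prop}\label{comparison}
Let $\T$ be a Tannakian category over $F$ with a fibre functor $\omega$ over $F$.
Every fibre functor $\eta$ of $\T$ over $\Ad$ is isomorphic to
$\omega\otimes_F\Ad$.
\end{prop}

\begin{proof}
For a Tannakian subcategory $\T'$, let $G'$ be the automorphism group of
$\omega|_{\T'}$. The tensor isomorphisms from $\omega|_{\T'}\otimes_F\Ad$ to
$\eta|_{\T'}$ form a $G'$-torsor $P'$ over $\Ad$ \cite[3.2]{DM}. By Zorn's lemma
there is a maximal pair $(\T',\theta)$ with $\theta\in P'(\Ad)$.

Let $\T''$ be generated by $\T'$ and an object $M$, and define $G''$ and $P''$ in
the same way. By \ref{recalltannaka}, $G''\to G'$ is faithfully flat and its
kernel $K$ is a linear algebraic group over $F$, which is smooth. The fibre of
$P''\to P'$ above $\theta$ is a $K$-torsor over $\Ad$. It is therefore affine,
smooth and surjective over $\Spec\Ad$, and it has a section by Lemma
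\ref{sections}. So $\theta$ extends to $\T''$, and maximality gives $M\in\T'$.
\end{proof}

\subsection{Global lattices}

\begin{lm}\label{lattice}
Let $V$ be a finite dimensional $F$-vector space, and let $\widehat\Lambda$ be
the $\widehat R$-span of an $\Ad$-basis of $V\otimes_F\Ad$. There is a unique
finitely generated projective $R$-submodule $\Lambda\subset V$ such that
$\Lambda\otimes_RF=V$ and $\Lambda\otimes_R\widehat R=\widehat\Lambda$. It is
equal to $V\cap\widehat\Lambda$.
\end{lm}

\begin{proof}
If $\Lambda$ exists, it is a direct summand of a free module of finite rank, so
the equality $F\cap\widehat R=R$ gives $\Lambda=V\cap\widehat\Lambda$.

For existence, write $V=F^d$ and $\widehat\Lambda=g\widehat R^{\,d}$ with
$g\in\GL_d(\widehat R[1/n])$ for some $n$. The components $g_\ell$ with
$\ell\nmid n$ lie in $\GL_d(R_\ell)$, so we may replace them by $1$ without
changing $\widehat\Lambda$. The finitely many other components lie in
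$\GL_d(L\otimes\QQ_\ell)$ for a single number field $L\subset F$. The ring
$R_L=R\cap L$ is a Dedekind ring whose maximal ideals are the places above
$\Sigma$. Hence there is an $R_L$-lattice $\Lambda_L\subset L^d$ with
$\Lambda_L\otimes\ZZ_\ell=g_\ell(R_L\otimes\ZZ_\ell)^d$ for all $\ell\in\Sigma$.
The module $\Lambda=\Lambda_L\otimes_{R_L}R$ is finitely generated and
projective, so
$\Lambda\otimes_R\widehat R=\prod_\ell\Lambda\otimes_RR_\ell=\widehat\Lambda$.
\end{proof}

\begin{thm}\label{gluing}
Let $F$, $\Sigma$ and $R$ be as in \ref{adeles}. Assume that $\C$ has a
realization over $\ZZ_\ell$ for each $\ell\in\Sigma$.
\begin{itemize}
\item[(a)] There exist a numerical realization $\omega$ over $F$ and, for each
$\ell\in\Sigma$, a numerical realization $H'_\ell$ over $\ZZ_\ell$.
\item[(b)] For any such $\omega$ and $H'_\ell$, there is a numerical realization
$H$ over $R$ with isomorphisms of realizations
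$$H\otimes_RF\simeq\omega\qquad\text{and}\qquad
H\otimes_RR_\ell\simeq H'_\ell\otimes_{\ZZ_\ell}R_\ell\quad(\ell\in\Sigma)\, .$$
\end{itemize}
\end{thm}

\begin{proof}
The realizations $H'_\ell$ are given by Proposition \ref{degeneration}. The
realization $\omega$ is given by Lemma \ref{tannakian} and Proposition
\ref{neutral}, which applies by \ref{uniform}. This proves (a).

For (b), put
$$\widehat H(M)=\prod_{\ell\in\Sigma}H'_\ell(M)\otimes_{\ZZ_\ell}R_\ell\, .$$
All the $H'_\ell(M)$ are free of the same rank $d(M)$. So $\widehat H(M)$ is a
free $\widehat R$-module of rank $d(M)$, and $\widehat H$ is a numerical
realization over $\widehat R$. Then $\widehat H\otimes\QQ$ extends to a fibre
functor of $\T_F$ over $\Ad$. Proposition \ref{comparison} gives a tensor
isomorphism $\omega\otimes_F\Ad\simeq\widehat H\otimes\QQ$, which we use to
identify the two functors. We set
$$H(M)=\omega(M)\cap\widehat H(M)\, .$$
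This is an additive subfunctor of $\omega$. By Lemma \ref{lattice}, $H(M)$ is
finitely generated and projective, with $H(M)\otimes_RF=\omega(M)$ and
$H(M)\otimes_R\widehat R=\widehat H(M)$.

The isomorphism $\omega(M)\otimes_F\omega(N)\simeq\omega(M\otimes N)$ sends
$H(M)\otimes_RH(N)$ to a finitely generated projective lattice whose extension
to $\widehat R$ is $\widehat H(M\otimes N)$. By the uniqueness in Lemma
\ref{lattice}, this lattice is $H(M\otimes N)$. In the same way $H(\unit)=R$.
Thus $H$ is a tensor subfunctor of $\omega$. The isomorphism over $R_\ell$ is
obtained by extending scalars along the projection $\widehat R\to R_\ell$.
\end{proof}

Theorem \ref{thm4} is the case where $F=\QQ^{\sol}$ and $\Sigma$ is the set of
all primes.

\section{Weil cohomologies in positive characteristic}

\emph{From now on, $k$ has characteristic $p>0$ and $F=\QQ^{\sol}$.}

\subsection{The classical theories}

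\begin{paragr}
The objects of $\Chow(k)$ are the finite formal sums of pairs $(X,n)$, where $X$
is a smooth projective equidimensional $k$-scheme and $n$ is an integer. The
morphisms are given by
$$\Hom\big((X,m),(Y,n)\big)=\mathit{CH}^{\dim X+n-m}(X\times_kY)\, .$$
We identify $X$ with $(X,0)$. The Lefschetz motive is $(\Spec k,-1)$. After
passing to a small model, $\Chow(k)$ is a tensor category. We need not add images
of projectors, since any functor to $\Gr(A)$ extends to them.

For $\ell\neq p$, the formula
$$H^i_\ell(X,n)=H^{i+2n}_{\text{\'et}}(X_{\overline k},\ZZ_\ell(n))/\text{torsion}$$
defines a Weil cohomology with coefficients in $\ZZ_\ell$. Indeed, the K\"unneth
formula and Poincar\'e duality hold for the cohomology complexes, hence for their
cohomology modulo torsion, and cycles have integral classes \cite{SGA}.

For $k=\FF_p$, crystalline cohomology modulo torsion is in the same way a Weil
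cohomology $H_p$ with coefficients in $\ZZ_p$. The K\"unneth formula and
Poincar\'e duality are in \cite{Ber}, and cycle classes are in \cite{GM} and, with
integral coefficients, in \cite{Gros}.
\end{paragr}

\begin{paragr}\label{KM}
Let $X$ be smooth and projective over a finite field. By Deligne \cite{DelWeil}
and Katz--Messing \cite[Theorems 1 and 2]{KM}, there is for each $i$ a polynomial
with rational coefficients whose value at the Frobenius endomorphism acts as the
projector onto degree $i$, in $\ell$-adic cohomology for all $\ell\neq p$ and in
crystalline cohomology. If $X$ is not geometrically connected, one applies this to
its components over a finite extension, using a power of Frobenius.
\end{paragr}

\subsection{Adjoining the K\"unneth projectors}

\begin{paragr}\label{defC}
We consider two cases.
\begin{itemize}
\item[(I)] $k=\FF_p$, and $\Sigma$ is the set of all primes, so that
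$R=\ZZ^{\sol}$.
\item[(II)] $k$ is arbitrary, and $\Sigma$ is the set of primes different from
$p$, so that $R=\ZZ^{\sol}[1/p]$.
\end{itemize}
The theories $H_\ell$ together define a tensor functor
$$H_\Sigma:\Chow(k)\longrightarrow\prod_{\ell\in\Sigma}\Gr(\ZZ_\ell)\, .$$
Let $\pi^i_M$ be the projector of $H_\Sigma(M)$ onto degree $i$. We define a
category $\C$ with the same objects as $\Chow(k)$. Its morphism groups are the
smallest subgroups of the groups $\Hom(H_\Sigma(M),H_\Sigma(N))$ which contain the
images of correspondences and the $\pi^i_M$, and which are stable under
composition and tensor product. This is an additive monoidal category with
duals. The $\pi^i_M$ commute with all morphisms, and
$\pi^n_{M\otimes N}=\sum_{i+j=n}\pi^i_M\otimes\pi^j_N$.

We give $\C$ the symmetry obtained by composing the one from $\Chow(k)$ with
$\sum_{i,j}(-1)^{ij}\pi^i_M\otimes\pi^j_N$. This cancels the Koszul signs. So $\C$
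is a tensor category, and forgetting the grading turns each $H_\ell$ into a
realization of $\C$ over $\ZZ_\ell$.
\end{paragr}

\begin{lm}\label{rational}
The ring $\End_\C(\unit)\subset\prod_{\ell\in\Sigma}\ZZ_\ell$ consists of rational
numbers, embedded diagonally. If $k$ is finite, every morphism of $\C$ has a
non-zero multiple which is the image of a correspondence.
\end{lm}

\begin{proof}
Let $k$ be finite. The second assertion holds for the $\pi^i_M$ by \ref{KM}, and
it is preserved by sums, compositions and tensor products. The first assertion
follows, since $\mathit{CH}^0(\Spec k)=\ZZ$.

Let now $k$ be arbitrary, so that $p\notin\Sigma$. An endomorphism $a$ of $\unit$
is given by a finite expression in correspondences and projectors. Represent the
correspondences by cycles. There is an integral $\FF_p$-scheme $S$ of finite
type, with function field contained in $k$, over which the varieties in this
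expression extend to smooth projective schemes, and the components of the cycles
to flat closed subschemes. We take products as models of products. Choose a
closed point $s$ of $S$. For each $\ell\in\Sigma$, smooth and proper base change
identifies the cohomology of the geometric generic fibres with that of the
geometric fibres at $s$. These identifications respect degrees, cup products,
traces and the classes of the chosen cycles \cite{SGA}. So the component of $a$
at $\ell$ is the value of the same expression on the fibres at $s$. By the case
of a finite field, it is a rational number independent of $\ell$.
\end{proof}

\begin{paragr}\label{regrade}
Let $H$ be a realization of $\C$ over a domain $A$ of characteristic zero. Grade
$H(M)$ by the images $H^i(M)$ of the projectors $H(\pi^i_M)$. The formulas of
\ref{defC} show that the composite of $H$ with $\Chow(k)\to\C$ becomes a tensor
functor to $\Gr(A)$. For an endomorphism $f$ of $M$, any $n\geq0$ and any
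$\ell\in\Sigma$, we have
$$\tr\big(f^n\,|\,H^i(M)\big)=\tr(f^n\pi^i_M)=\tr\big(f^n\,|\,H^i_\ell(M)\big)\, .$$
So $H^i(M)$ and $H^i_\ell(M)$ have the same rank, and $f$ has the same
characteristic polynomial on both. In particular, $H$ is a Weil cohomology with
coefficients in $A$. An isomorphism of realizations of $\C$ induces an
isomorphism of Weil cohomologies.
\end{paragr}

\subsection{Construction and comparison}

\begin{prop}\label{main}
In cases {\rm(I)} and {\rm(II)}, there is a Weil cohomology $H$ with coefficients
in $R$ which satisfies Theorem \ref{thm2}, and properties 1 and 2 of Theorem
\ref{thm1}. It kills every cycle killed by one of the $H_\ell$. In case {\rm(I)},
it kills exactly the numerically trivial cycles.
\end{prop}

\begin{proof}
By Lemma \ref{rational} and Example \ref{solvable}, Theorem \ref{gluing} applies
to $\C$. It gives numerical realizations $H$ over $R$ and $H'_\ell$ over
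$\ZZ_\ell$, with $H\otimes_\ZZ\ZZ_\ell\simeq H'_\ell\otimes_\ZZ R$. By
\ref{regrade}, these are Weil cohomologies with the required ranks and
characteristic polynomials. The modules $H^i(X)$ are free by Example
\ref{solvable}.

A cycle on $X$ is a morphism $z:\unit\to M$, with $M=(X,n)$. Its image in $\C$
is in $\N$ if and only if $gz=0$ for all $g:M\to\unit$ in $\C$. The rational
number $gz$ can be computed in any one $H_\ell$. So $H_\ell(z)=0$ implies
$z\in\N$, and hence $H(z)=0$. In case (I), every $g$ has a non-zero multiple which
is a correspondence, so a numerically trivial cycle lies in $\N$. Conversely, a
cycle killed by $H$ is numerically trivial, because $H$ computes intersection
numbers.

Assume finally that the K\"unneth projectors of $H_\ell\otimes\QQ$ are algebraic,
and that $H_\ell$ kills numerically trivial cycles. We show that $H_\ell$ is a
numerical realization of $\C$, so that we may choose $H'_\ell=H_\ell$ in Theorem
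\ref{gluing}(b). By duality it is enough to consider $f:\unit\to M$ in $\N$. By
the first assumption, $H_\ell(f)$ is the class of a cycle $z$ with rational
coefficients. For every correspondence $g:M\to\unit$ we have $gz=gf=0$. So $z$ is
numerically trivial, and $H_\ell(f)=0$ by the second assumption.
\end{proof}

This proves Theorem \ref{thm2}. It also proves Theorem \ref{thm1} when $k=\FF_p$,
and when $k$ is not algebraic over $\FF_p$.

\subsection{Algebraic extensions of the prime field}

\begin{paragr}
Over $\overline{\FF}_p$, Serre's argument rules out a Weil cohomology with
coefficients in $\ZZ_p$, so Theorem \ref{gluing} does not apply directly. We extend
the theory $H$ of case (I) instead. For a scheme $X$ over $\FF_q$, let $X^\circ$
denote the same scheme viewed over $\FF_p$.

Put $E_q=H(\Spec(\FF_q)^\circ)$ and $C=\mathrm{Gal}(\FF_q/\FF_p)$. The commutative
$R$-algebra $E_q$ is free of rank $|C|$ and carries an action of $C$. The
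decomposition $\FF_q\otimes_{\FF_p}\FF_q=\prod_C\FF_q$ and the K\"unneth formula
give $E_q\otimes_RE_q=\prod_CE_q$. So $\Spec E_q$ is a $C$-torsor over $R$. This
torsor is trivial, because $R$ is normal and $\QQ^{\sol}$ has no proper abelian
extension. Hence $E_q\simeq R^{C}$. The sets of $R$-algebra maps $E_q\to R$ are
finite and non-empty, so we can choose such maps $e_q$ compatibly with all
inclusions of finite subfields of $\overline{\FF}_p$.
\end{paragr}

\begin{prop}\label{extension}
The formula $H_q(X)=H(X^\circ)\otimes_{E_q,e_q}R$ defines Weil cohomologies over
the fields $\FF_q$ which are compatible with base change. They induce a Weil
cohomology over $\overline{\FF}_p$ with coefficients in $\ZZ^{\sol}$ which has the
three properties of Theorem \ref{thm1}.
\end{prop}

\begin{proof}
For $X$ and $Y$ over $\FF_q$, the scheme $(X\times_{\FF_q}Y)^\circ$ is the open and
closed part of $X^\circ\times_{\FF_p}Y^\circ$ which lies above the diagonal of
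$\Spec(\FF_q\otimes_{\FF_p}\FF_q)$. This has two consequences. First, a
correspondence over $\FF_q$ is a correspondence over $\FF_p$, compatibly with
composition, and it acts $E_q$-linearly by the projection formula. Second, the
K\"unneth formula over $\FF_p$ restricts to an isomorphism
$$H(X^\circ)\otimes_{E_q}H(Y^\circ)\simeq H\big((X\times_{\FF_q}Y)^\circ\big)\, ,$$
natural with respect to correspondences. So $X\mapsto H(X^\circ)$ defines a tensor
functor from $\Chow(\FF_q)$ to $\Gr(E_q)$, and $H_q$ is a Weil cohomology.

Taking $Y=\Spec\FF_{q'}$ for an extension $\FF_{q'}$ of $\FF_q$, we get
$H_{q'}(X_{\FF_{q'}})\simeq H_q(X)$. These isomorphisms are monoidal, natural and
transitive. As $\Chow(\overline{\FF}_p)$ is the filtered colimit of the categories
$\Chow(\FF_q)$, they define a Weil cohomology over $\overline{\FF}_p$.

Let us check its properties on a variety $X$ defined over $\FF_q$. A numerically
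trivial cycle on $X$ is numerically trivial on $X^\circ$, so it is killed by $H$
and by $H_q$. The converse holds for any Weil cohomology over a domain of
characteristic zero. As a cycle killed by $H_\ell$ is numerically trivial, this
gives property 3.

Apply \ref{KM} to $X^\circ$, taking the polynomial to be one in a power of the
$q$-Frobenius. We obtain a correspondence $\varpi^i$ of $X$ over $\FF_q$, with
rational coefficients, which acts as the projector onto degree $i$ on
$H_\ell(X^\circ)\otimes\QQ$ for all $\ell$. A multiple of $\varpi^i$ is thus equal
in $\C$ to the same multiple of $\pi^i_{X^\circ}$. Hence $\varpi^i$ also acts as
the projector onto degree $i$ on $H(X^\circ)\otimes\QQ$. It does the same on the
direct factors $H_q(X)\otimes\QQ$ and $H_\ell(X)\otimes\QQ$. For a
self-correspondence $f$ of $X$, the traces of $f^n$ on $H^i_q(X)$ and on
$H^i_\ell(X)$ are then both equal to $(-1)^i$ times the categorical trace of
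$f^n\varpi^i$ in $\Chow(\FF_q)\otimes\QQ$. This gives property 2 and the equality
of ranks. Freeness follows from Example \ref{solvable}.
\end{proof}

For $k$ algebraic over $\FF_p$, we compose this theory with base change to
$\overline{\FF}_p$. Numerical triviality is not affected by algebraic extensions of
the base field, so the proof of Theorem \ref{thm1} is complete.

\subsection{Mixed motives}

\begin{paragr}\label{weights}
Let $k$ be perfect. Bondarko \cite{Bon} has shown that $\DM(k,\ZZ[1/p])$ has a
bounded weight structure whose heart $\mathcal H$ is the idempotent completion of
$\Chow(k)\otimes\ZZ[1/p]$. Here $(X,n)$ corresponds to $M(X)^\vee(n)[2n]$. The
heart contains the unit and is stable under tensor product. By a theorem of Aoki
\cite{Aok}, the weight complex functor
$$w:\DM(k,\ZZ[1/p])\longrightarrow K^b(\mathcal H)$$
is therefore symmetric monoidal. It is triangulated, and it restricts to the
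inclusion on $\mathcal H$.
\end{paragr}

\begin{proof}[Proof of Theorem \ref{thm3}]
The theory $H$ of case (II) extends to a tensor functor $\mathcal H\to\Gr(R)$,
since $p$ is invertible in $R$ and $\Gr(R)$ is idempotent complete. Taking total
complexes, with the usual signs, is a symmetric monoidal triangulated functor
from $K^b(\Gr(R))$ to $D^{\mathit{perf}}(R)$. We define $\rho$ as the composite
$$\DM(k,\ZZ[1/p])\xrightarrow{\ w\ }K^b(\mathcal H)\xrightarrow{\ H\ }
K^b(\Gr(R))\longrightarrow D^{\mathit{perf}}(R)\, .$$
It preserves duals, and it sends $M(X)^\vee$ to $\bigoplus_iH^i(X)[-i]$ when $X$ is
smooth and projective.
\end{proof}

\begin{rem}
For any smooth $k$-scheme $X$ we thus get a perfect complex $\rho(M(X))^\vee$ of
$\ZZ^{\sol}[1/p]$-modules. It inherits from $M(X)$ homotopy invariance,
Mayer--Vietoris triangles for the Nisnevich topology, Gysin triangles and the
K\"unneth formula. We do not claim that it satisfies \'etale descent, nor that its
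Betti numbers are the $\ell$-adic ones when $X$ is not projective.
\end{rem}

\end{document}
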